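\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title[Real moments and the Kuznetsov formula on $GL(n)$]{Real Moments of $L$-Functions from the Kuznetsov Formula on $GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F66; Secondary 11F72, 11M50}

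\begin{document}

\begin{abstract}
Keating and Snaith predicted the $2k$-th moment of central $L$-values for every real $k>0$, with a constant given by the Barnes $G$-function.
Over number fields, asymptotic formulas have been available only at integer exponents.
We prove the prediction unconditionally, for all real $k>0$, in harmonically weighted families of cusp forms on $GL(n)$ over $\Q$, as first the level tends to infinity through a suitable set of primes and then $n$ tends to infinity.
The main tool is a Kuznetsov formula whose off-diagonal terms stay negligible for mollifiers of length any fixed power of the conductor, once $n$ is large enough.
\end{abstract}

\maketitle

Much of the interest in Kuznetsov formulas comes from moments of $L$-functions.
For a unitary family of conductor $q$, Keating and Snaith \cite{KS} conjectured that the average of $|L(\frac12)|^{2k}$ is asymptotic to
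\[ a_k\,g_k\,(\log q)^{k^2}, \qquad g_k=\frac{G(k+1)^2}{G(2k+1)}, \]
for every real $k>0$.
Here $G$ is the Barnes function and $a_k$ is an Euler product.
Our aim is to prove this for cusp forms on $GL(n)$ in the limit of large rank.

Earlier results fall into three groups.
In low rank there are asymptotic formulas for small integers $k$, such as the sixth moments of Conrey, Iwaniec and Soundararajan \cite{CIS} and of Chandee and Li \cite{CL}, which agree with the refined conjectures of \cite{CFKRS}.
In higher rank, Blomer \cite{Bl12}, Jana \cite{Ja2}, Jana and Nunes \cite{JN}, Yang \cite{Ya}, and Dobrowolski, Jana and Nunes \cite{DJN} treat second moments of Rankin--Selberg $L$-functions, which are analogues of high integer moments.
For real $k$, the order of magnitude is known in many cases, sometimes under the Riemann hypothesis \cite{HB,So,Ha,RS,HRS,HS}.
We know of no family over a number field in which an asymptotic formula at the central point has been proved for a single non-integer value of $2k$.

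On $GL(3)$, Buttcane's description of the weight functions \cite{Bu} made the Kuznetsov formula precise enough to give subconvexity \cite{BB}.
On $GL(n)$ the formula has given density theorems and orthogonality relations \cite{Bl23,GSW,Ja1}, by estimates which apply to arbitrary coefficients.
A real moment asks for more.
Since $|L(\frac12)|^{2k}$ has no approximate functional equation, we must find the distribution of the mollified $L$-function.
This takes all of its moments, and hence mollifiers of unbounded length, as in Farmer's conjecture for the zeta function \cite{Fa}.
At such lengths the coefficients have to be chosen with care.

We now describe the family.
Fix a cuspidal representation $\varrho$ of $GL_n(\mathbb{F}_3)$ with $\varrho(-1)=-1$.
For a prime $q>3$, consider the cuspidal representations $\pi$ of $GL_n(\A)$ over $\Q$, with central character trivial on $\R_{>0}$, such that $\pi_\infty$ is spherical, $\pi_3$ contains $\varrho$, $\pi_q$ has conductor $q$, and all other components are unramified.
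Then $\pi_3$ is supercuspidal, its Euler factor is $1$, and $\pi$ has conductor $3^nq$.
We write $\E$ for the average over these $\pi$ with the weights \eqref{eq:weight} of the Kuznetsov formula.
Up to local factors, these are the harmonic weights $1/L(1,\pi,\mathrm{Ad})$ times a rapidly decaying function of $\pi_\infty$.

\begin{thm}\label{thm:KS}
For each $n$ there is an infinite set $\mathcal{Q}_n$ of primes such that, locally uniformly for real $k>0$,
\[ \lim_{n\to\infty}\ \limsup_{\substack{q\to\infty\\ q\in\mathcal{Q}_n}}\ \left|\frac{\E\,|L(\frac12,\pi)|^{2k}}{(\frac23\log q)^{k^2}}-\frac{G(k+1)^2}{G(2k+1)}\right|=0. \]
\end{thm}

Taking one sufficiently large $q\in\mathcal{Q}_n$ for each $n$, we get a single sequence of families in which the Keating--Snaith conjecture holds for all real $k>0$.
The arithmetic factor $(\frac23)^{k^2}$ comes from the missing Euler factor at $3$.
For example, $\E|L(\frac12,\pi)|\sim G(\frac32)^2(\frac23\log q)^{1/4}$ along this sequence.

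The proof applies to every homogeneous statistic near the central point.
Put $\LL=\log(3^nq)$, and let $\mathcal{U}_N$ be the unitary group with its Haar probability measure.

\begin{thm}\label{thm:general}
Let $k,R>0$.
Let $\Phi$ be a continuous function on the Banach space of functions holomorphic in $|a|<R$ and continuous in $|a|\le R$, and suppose that $\Phi(cf)=|c|^{2k}\Phi(f)$ for $c\in\C$.
Then
\[ g(\Phi)=\lim_{N\to\infty}N^{-k^2}\int_{\mathcal{U}_N}\Phi\bigl(a\mapsto\det(1-e^{-a/N}A)\bigr)\,dA \]
exists, and
\[ \lim_{n\to\infty}\ \limsup_{\substack{q\to\infty\\ q\in\mathcal{Q}_n}}\ \left|\frac{\E\,\Phi\bigl(a\mapsto L(\frac12+\frac{a}{\LL},\pi)\bigr)}{(\frac23\log q)^{k^2}}-g(\Phi)\right|=0. \]
\end{thm}

For $\Phi(f)=|f(0)|^{2k}$ we have $g(\Phi)=g_k$ by \cite{KS}.
Other choices give the joint moments $|L|^{2k-2l}|L'|^{2l}$ for real $0\le l\le k$, and products of real powers of $|L|$ at points a distance $O(1/\log q)$ apart.

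Remarks:
\begin{enumerate}
\item Neither the Riemann hypothesis nor the Ramanujan conjecture is assumed for any $L$-function.
\item The set $\mathcal{Q}_n$ avoids the levels influenced by a Landau--Siegel zero of a cusp form of smaller rank. If there are no such zeros, it contains all large primes; see section \ref{sect:aside}.
\item The limit in $n$ is essential to the method. We do not obtain an asymptotic formula for fixed $n$.
\end{enumerate}

We do not estimate any Kloosterman sum or Bessel function.
Instead we sum the Poincar\'e series first over the mirabolic subgroup, as in the converse theorem \cite{CPS}, and view the result as a function of a lattice.
All off-diagonal terms are then supported on lattices with a vector of length about $1/q$.
On those lattices the series is governed by the correlation of its coefficients with cusp forms of bounded rank and small conductor.
For the M\"obius function such correlations cannot be excluded unconditionally, so in section \ref{sect:primes} we remove them by slightly changing the weights of the primes.
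Section \ref{sect:geom} proves the resulting Kuznetsov formula, Theorem \ref{thm:Kuz}.
In section \ref{sect:moments} we find the distribution of the mollified $L$-function when the family is weighted by a real power of a short Euler product, in the spirit of the hybrid model of \cite{GHK}, and deduce the theorems.

\section{Background}

\subsection{Groups and lattices}
The group $GL_n$ acts on row vectors from the right.
Let $v=(0,\dots,0,1)$, let $P$ be its stabilizer, and let $U$ be the upper triangular unipotent group.
Let $K(c)\subset GL_n(\widehat\Z)$ be the principal congruence subgroup, and let $\RR$ denote right translation.
Fix a character $\psi$ of $\A/\Q$ which has conductor $3\Z_3$ at $3$ and is unramified at the other primes.
We extend it to $U(\A)$ as usual, and put
\[ W_\varphi(g)=\int_{U(\Q)\backslash U(\A)}\varphi(ug)\overline{\psi(u)}\,du. \]

To $g\in GL_n(\A)$ we attach the lattice
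\[ \Omega_g=\{x\in\Q^n: xg_f\in\widehat\Z^n\},\qquad |x|=\|xg_\infty\|, \]
of covolume $|\det g|$.
If $y\in GL_n(\A_f)$ is integral and $|\det y|=1/m$, then $\Omega_{gy}$ contains $\Omega_g$ with index $m$.
We write $\lambda_1\le\dots\le\lambda_n$ for the successive minima, and $\lambda_i^*$ for those of the dual lattice.
Then $\prod\lambda_i\asymp|\det g|$ and $\lambda_i\lambda^*_{n+1-i}\asymp1$.

A quantity is \textit{negligible} if it is $O_A(q^{-A})$ for every $A$, with $n$ fixed.
The exponent in $q^{O(1)}$ may depend on $n$, but never on $A$ or on the order of a derivative.
We will twice use the following consequence of Fourier expansion.
\begin{itemize}
\item[$(*)$] Suppose that a function on a Euclidean space has all derivatives $\ll q^{O(1)}$, and that it has a spanning set of periods of length $\ll q^{-c}$, with $c>0$ fixed. Then it differs negligibly from its mean.
\end{itemize}

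\subsection{Hecke polynomials}\label{sect:Hecke}
A \textit{polynomial} will mean a polynomial $D$ in variables $\tau(m)$, where $m=p^j$ runs over the powers of primes $p\ne3,q$.
We give $\tau(m)$ degree $m$ and multiply degrees.
The \textit{length} of $D$ is the largest degree that occurs.
The value $D(\pi)$ is obtained by substituting for $\tau(p^j)$ the $j$-th power sum $\tau_\pi(p^j)$ of the Satake parameters.
It is the eigenvalue of $\RR(T_D)$, where $T_D$ is a spherical Hecke operator supported on integral matrices whose index is at most the length of $D$.

Write $u=u(m)=(\log m)/\LL$ and $e_a=e^{-au}$.
For functions $c,c'$ of $m=p^j$, put
\[ S(c)=\sum_m\frac{c(m)\tau(m)}{j\sqrt m},\qquad \langle c,c'\rangle=\sum_m\frac{c(m)\overline{c'(m)}}{jm},\qquad L(a)=\exp S(e_a). \]
Thus $L(a)$ is the Dirichlet series for $L(\frac12+\frac a\LL,\pi)$ without its factor at $q$.

In the \textit{Gaussian model}, the $\tau(p^j)/\sqrt j$ are independent standard complex Gaussians, so that
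\begin{equation}\label{eq:exp}
\langle\exp S(c),\exp S(c')\rangle=\exp\langle c,c'\rangle.
\end{equation}
This is the Hall inner product at each prime, and the products of Schur functions form an orthonormal basis \cite[I.4]{Mac}.
The Sato--Tate inner product $\langle\,,\rangle_n$ is defined by Haar measure on $\mathcal{U}_n$ at each prime.
It is obtained by discarding the partitions with more than $n$ rows, so its norm is at most the Gaussian norm.
If $|c|\le C$, the discarded part of $\exp S(c)$ carries a proportion at most
\begin{equation}\label{eq:rows}
\sum_p\sum_{d>n}\binom{C^2+d-1}{d}p^{-d}
\end{equation}
of the squared norm, and this tends to $0$ as $n\to\infty$.

Fix a smooth function $w$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.
The truncation $[D]_\lambda$ multiplies the part of $D$ of degree $m$ by $w(u(m)/\lambda)$.
With $\widetilde w(z)=-z^{-1}\int w'(u)e^{zu}du$, we have
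\begin{equation}\label{eq:trunc}
[\exp S(c)]_\lambda=\int_{(1)}\widetilde w(z)\exp S(c\,e_{z/\lambda})\frac{dz}{2\pi i}.
\end{equation}

\subsection{Poincar\'e series}
Fix $f_\infty\in C_c^\infty(GL_n(\R)/O(n))$ such that $\int_{\R_{>0}}\int_{U(\R)}f_\infty(zug)\psi(u)\,du\,d^\times z$ is not identically zero.
Let $f_3=\overline{\operatorname{tr}\varrho}$ on $GL_n(\Z_3)$, extended by zero, and let $f_p$ be the indicator function of $GL_n(\Z_p)$ for the other primes.
With $f=\prod f_p$, the infinite place included, define
\[ W_f(g)=\int_{U(\A)}f(ug)\psi(u)\,du,\qquad \theta(g)=\sum_{\gamma\in U(\Q)\backslash P(\Q)}W_f(\gamma g),\qquad\theta_D=\theta*T_D, \]
where $(F*T)(g)=\int F(gy^{-1})T(y)\,dy$.
The function $\theta$ is smooth and compactly supported on $P(\Q)\backslash GL_n(\A)$.
If $D$ has length at most $q^B$, then on the support of $\theta_D$ we have
\begin{equation}\label{eq:support}
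v\in\Omega_g,\qquad|v|\asymp1,\qquad\lambda_n\ll1,\qquad\lambda_1\cdots\lambda_n\gg q^{-B}.
\end{equation}
Since $\varrho$ is cuspidal, the constant term of $\theta_D$ vanishes along the radical of any proper parabolic subgroup, provided this radical lies in $P$.

The Whittaker coefficient of a mirabolic series is the function being summed \cite[\S6]{CPS}, so passing from $W_f*T_D$ to $\theta_D$ preserves inner products.
By the formula of Shintani and Casselman--Shalika \cite{CS}, the primes other than $3$ contribute exactly $\langle D,D'\rangle_n$ to $\langle\theta_D,\theta_{D'}\rangle$.

Let $\omega_q(g)$ be $(q^n-1)^{1/2}$ if $vg_q\in v+q\Z_q^n$, and $0$ otherwise.
The Poincar\'e series of level $q$ is
\[ \Theta_D(g)=\sum_{\gamma\in P(\Q)\backslash GL_n(\Q)}(\omega_q\theta_D)(\gamma g). \]
It is cuspidal, so unfolding and Parseval's identity give
\begin{equation}\label{eq:Parseval}
\sum_\pi w_\pi D(\pi)\overline{D'(\pi)}=\int_{\R_{>0}}\langle\Theta_D,\RR(z)\Theta_{D'}\rangle\,d^\times z,
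\end{equation}
where, with $\varphi$ running over an orthonormal basis of $\pi$,
\begin{equation}\label{eq:weight}
w_\pi=\sum_\varphi\Bigl|\int_{GL_n(\A)}\omega_q(g)f(g)W_\varphi(g)\,dg\Bigr|^2.
\end{equation}
If $w_\pi\ne0$, then $\pi_q$ has conductor dividing $q$.
Its central character is odd because $\varrho(-1)=-1$.
So $\pi$ belongs to our family, and $\pi_q$ is induced from $n-1$ unramified characters and one ramified character $\chi$, which is unitary.
The average $\E$ is taken with the weights $w_\pi/\sum w_\pi$.

\subsection{Theorems on zeros}\label{sect:zeros}
Fix $J\ge1$, and put $\eta=1/(J^2+1)$.
Here and in section \ref{sect:primes}, constants may depend on $J$.
For large $X$, put $\ell=\log X$.
Let $\TT$ be the set of cuspidal representations of $GL_j(\A)$, $j\le J$, with central character trivial on $\R_{>0}$ and analytic conductor at most $X$.
It contains the trivial character $\one$.
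Let $\ZZ(\sigma,\sigma')$ be the multiset of zeros $\rho=\beta+i\gamma$ of $L(s,\sigma\times\widetilde\sigma')$ with $\beta\ge1-\eta$ and $|\gamma|\le X^3$.
Let $\ZZ(\sigma)$ be the disjoint union of these over $\sigma'\in\TT$.
We use the following known results.
\begin{enumerate}
\item[(Z1)] The local exponents of a cusp form on $GL_j$ have real part at most $\frac12-\frac1{j^2+1}$ in absolute value \cite{LRS,MS}.
\item[(Z2)] We have $|\TT|\ll X^{O(1)}$, and $\ZZ(\sigma)$ contains $O(X^{O(x)})$ zeros with $\beta\ge1-x$. This is the log-free density estimate of Pascadi and Thorner \cite[Theorem 1.5, Corollary 1.8]{PT}.
\item[(Z3)] Every zero in $\ZZ(\sigma)$ has $1-\beta\gg X^{-O(1)}$, by Brumley \cite{Br}.
\end{enumerate}
We also need two power sum inequalities \cite[pp.~94, 173]{Mo}.
\begin{enumerate}
\item[(P1)] If $K\ge M$, then $|z_1^j+\dots+z_M^j|\ge(|z_1|/50)^j$ for some $j\in[K,2K]$.
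\item[(P2)] If $|z_i|\le|z_1|$ for all $i$, then $\Re\sum z_i^j\ge|z_1|^j/8$ for some $1\le j\le24\sum|z_i/z_1|$.
\end{enumerate}

\section{The corrected primes}\label{sect:primes}

We construct a small perturbation of the von Mangoldt function $\Lambda$ for which the prime number theorem for every $\sigma\in\TT$ holds with practically no error.
This amounts to inverting a Gram matrix.
The standard zero-free region is not known for general Rankin--Selberg $L$-functions, so the matrix may have many small eigenvalues.
We control them by the three principles behind Linnik's theorem.

Let $\Pi,\Pi'$ be isobaric sums of boundedly many twists $\sigma\otimes|\det|^{it}$, with $\sigma\in\TT$ and $|t|\le X^3$.
In the next two lemmas we omit the primes at which any of the representations involved is ramified.
For $0<x\le1$ and $j\ge1$, the Hermitian form
\[ A_j(\Pi,\Pi')=\frac{x^j}{(j-1)!}\sum_m\frac{\Lambda(m)\tau_\Pi(m)\overline{\tau_{\Pi'}(m)}(\log m)^{j-1}}{m^{1+x}} \]
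is positive semidefinite.
To a zero or pole $\rho$ of $L(s,\Pi\times\widetilde\Pi')$ attach the number $z=x/(1+x-\rho)$, so that $|z|^2\le\Re z\le1$.
The Hadamard factorization gives
\begin{equation}\label{eq:Hadamard}
\begin{aligned}
\Re A_1&=\sum_{\text{poles}}\Re z-\sum_{\text{nontrivial zeros}}\Re z+O(x\ell),\\
A_j&=\sum_{\text{poles}}z^j-\sum_{\text{zeros}}z^j\qquad(j\ge2).
\end{aligned}
\end{equation}
The first formula and Cauchy--Schwarz show that $\sum|z|^2\ll1+x\ell$.

\subsection{The exceptional zeros}
\begin{lem}\label{lem:unique}
There is $c_0\in(0,1)$ such that each $\ZZ(\sigma)$ contains at most one zero with $\beta>1-2c_0/\ell$.
\end{lem}
\begin{proof}
Suppose that there are two, for a sequence of values $c_0\to0$.
Put $\Pi_0=\sigma$, and choose twists $\Pi_1,\Pi_2$ of members of $\TT$ so that the two zeros become real zeros of $L(s,\Pi_0\times\widetilde\Pi_i)$.
There are only three pairs $i<j$.
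So we can choose $x$ with $c_0=o(x\ell)$ and $x\ell=o(1)$ such that the pole of each $L(s,\Pi_i\times\widetilde\Pi_j)$, if there is one, has either $z=1+o(1)$ or $z=o(1)$.
Write $i\sim j$ in the first case; then $\Pi_j$ is a twist of $\Pi_i$ with $t=o(x)$.
Ignoring terms $o(1)$, \eqref{eq:Hadamard} gives $A_1(\Pi_i,\Pi_i)\le1$, and $\Re A_1(\Pi_0,\Pi_i)\le-1$ unless $0\sim i$.

If $0\sim1$, then the first zero cancels the pole, and $A_1(\Pi_0,\Pi_0)=0$.
Cauchy--Schwarz now forces $0\sim2$, and the second zero makes $A_1(\Pi_0,\Pi_0)$ negative.
Hence $0\not\sim1$, and likewise $0\not\sim2$.
It follows that $\Pi_1$ and $\Pi_2$ both equal the unit vector $-\Pi_0$ for the form $A_1$.
So $A_1(\Pi_1,\Pi_2)=1$, which requires $1\sim2$.
But then both zeros contribute to $A_1(\Pi_0,\Pi_1)$, whose real part is at most $-2$.
This contradicts Cauchy--Schwarz.
\end{proof}

Call a zero \textit{exceptional} if $\beta>1-c_0/\ell$, and call $X$ \textit{regular} if $\ZZ(\one)$ has no exceptional zero.
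Put $\nu_\sigma=(1-\beta_0)\ell$ if $\ZZ(\sigma)$ has an exceptional zero with real part $\beta_0$, and $\nu_\sigma=1$ otherwise.
Since $\ZZ(\sigma',\sigma)=\overline{\ZZ(\sigma,\sigma')}$, an exceptional zero either joins two members of $\TT$ to each other, or is a real zero in $\ZZ(\sigma,\sigma)$.

\subsection{The repulsion}
The next proof uses both power sum inequalities, as in Thorner's work on Siegel's theorem \cite{Th}.

\begin{lem}\label{lem:repel}
Every non-exceptional zero in $\ZZ(\sigma)$ satisfies $(1-\beta)\ell\gg\log(1/\nu_\sigma)$.
\end{lem}
\begin{proof}
We may assume that there is an exceptional zero, in $\ZZ(\sigma,\sigma')$ say, and we write $\nu=\nu_\sigma$.
If $\sigma'=\sigma$, let $\Pi=\sigma$.
Otherwise let $\Pi$ be the sum of $\sigma$ and the twist of $\sigma'$ which makes the exceptional zero real.
For any $\Pi'$, each pole $1+it$ of $L(s,\Pi\times\widetilde\Pi')$ is then accompanied by a zero $\beta_0+it$.
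Take $x=\max(1-\beta,1/\ell)$ and $H=x\ell$.
Each such pair contributes $O(j\nu)$ to $A_j$, and we write $\sum'$ for a sum over the remaining zeros.
Since $H\le(1-\beta)\ell/c_0$, it is enough to show that $\nu\ge e^{-O(H)}$.

Positivity of $A_j(\Pi,\Pi)$ gives $\Re\sum'z^j\le O(j\nu)$ for $j\ge2$.
If one of these zeros has $|z|\ge10^{-5}$, we are done by (P2), applied to the numbers $z^2$.
Otherwise
\[ A_j(\Pi,\Pi)\ll j\nu+H\,10^{-5j}. \]
Choose a twist $\Pi'$ of a member of $\TT$ so that the given zero becomes the real zero $\beta$ of $L(s,\sigma\times\widetilde\Pi')$.
We have $A_j(\Pi',\Pi')\ll H$.
By Cauchy--Schwarz, the zeros of $L(s,\Pi\times\widetilde\Pi')$ therefore satisfy
\[ \sum\nolimits'z^j\ll j\nu+(Hj\nu)^{1/2}+H\,300^{-j}. \]
One of them has $z\ge\frac12$.
There are $O(H)$ with $|z|\ge\frac1{200}$, and the others contribute $O(H\,200^{-j})$.
Apply (P1) with $K$ a large multiple of $H$.
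We get $100^{-j}\ll j\nu+(Hj\nu)^{1/2}$ for some $j\ll H$, as required.
\end{proof}

\subsection{The weights}
\begin{thm}\label{thm:primes}
Given $J$ and $0<\varepsilon<\frac12$, there is $C\ge1$ with the following property.
For every large regular $X$ and every prime $q$, there is a function $\kappa$ on the prime powers $m\ge X^C$, vanishing on the powers of $q$ and of the primes up to $X$, such that
\begin{equation}\label{eq:close}
\sum_{y<m\le ey}|\kappa(m)-1|^2\frac{\Lambda(m)}m\ll\varepsilon\qquad(y\ge X^C).
\end{equation}
Moreover, let $\sigma\in\TT$, let $B$ be fixed, and let $F$ be supported in $[C\ell,B\ell]$ with $F^{(i)}\ll_iX^i$. Then for every $A$,
\begin{equation}\label{eq:PNT}
\sum_m\kappa(m)\tau_\sigma(m)\frac{\Lambda(m)}mF(\log m)=\one_{\sigma=\one}\int F(t)\,dt+O_A(X^{-A}).
\end{equation}
\end{thm}
\begin{proof}
Consider the Hermitian matrix, indexed by $\TT$, with entries
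\[ \KK(t)_{\sigma\sigma'}=\one_{\sigma=\sigma'}-\sum_{\rho\in\ZZ(\sigma,\sigma')}e^{(\rho-1)t}. \]
Let $\KK_0(t)$ be the same matrix with only the exceptional zeros retained.
By Lemma \ref{lem:unique} it is block diagonal, with blocks of size one or two, and $\KK_0(t)\ge\frac12\operatorname{diag}(\nu_\sigma)$ for $t\ge\ell$.
As $X$ is regular, the block of $\one$ is $(1)$.
For $t\ge(C-1)\ell$ and $C$ large, Lemma \ref{lem:repel} bounds the entries of $\KK-\KK_0$ by
\[ (\nu_\sigma\nu_{\sigma'})^{1/2}\sum_{\rho\text{ non-exceptional}}e^{(\beta-1)t/2}. \]
By (Z2), the last sum, summed also over $\sigma'$, is at most $\varepsilon/2$ if $C$ is large.
Schur's test gives
\begin{equation}\label{eq:Gram}
(1-\varepsilon)\KK_0(t)\le\KK(t)\le(1+\varepsilon)\KK_0(t).
\end{equation}

Take a smooth partition of unity $\omega_i(t)=\omega(X^2t-i)\ge0$, $i\in\Z$, and fix a member supported in $t\ge(C-1)\ell$.
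For a vector $\mathbf b=(b_\sigma)$ of polynomials of degree at most $d$, put $f_{\mathbf b}(m)=\sum_\sigma b_\sigma(\log m)\tau_\sigma(m)$.
Let $\|\cdot\|_i$ be the $\ell^2$-norm with weight $\omega_i(\log m)\Lambda(m)/m$ on the powers of primes $p>X$, $p\ne q$.
The explicit formula gives
\[ \|f_{\mathbf b}\|_i^2=\int\omega_i\sum_{\sigma,\sigma'}\KK_{\sigma\sigma'}b_\sigma\overline{b_{\sigma'}}\,dt+O_d\Bigl(X^{O(1)-C\eta}\int\omega_i\sum_\sigma|b_\sigma|^2dt\Bigr). \]
The error accounts for the omitted primes, by (Z1), for the zeros with $\beta<1-\eta$, and for those with $|\gamma|>X^3$, by partial integration.
For $C$ large, (Z3) shows that it is $o(1)$ times the main term.

By \eqref{eq:Gram}, the linear form $f_{\mathbf b}\mapsto\int\omega_ib_\one\,dt$ is therefore well defined, and has squared norm at most $(1+O(\varepsilon))\int\omega_i$.
Represent it as
\[ f\mapsto\sum_m\omega_i(\log m)\kappa_i(m)f(m)\frac{\Lambda(m)}m, \]
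with $\|\kappa_i\|_i$ equal to its norm.
The constant function $1$ has $\|1\|_i^2\le(1+O(\varepsilon))\int\omega_i$, and the form takes the value $\int\omega_i$ on it.
Expanding the square, we get $\|\kappa_i-1\|_i^2\ll\varepsilon\int\omega_i$.

Put $\kappa(m)=\sum_i\omega_i(\log m)\kappa_i(m)$.
Then \eqref{eq:close} follows by convexity.
Replacing $F$ by its Taylor polynomial on the support of each $\omega_i$ gives \eqref{eq:PNT} with error $O_d(X^{-d})$.
Finally, let $d$ tend to infinity sufficiently slowly with $X$.
\end{proof}

\section{The geometric side}\label{sect:geom}

\subsection{The mollifier}
Let $1/\delta$ be a large integer.
Apply Theorem \ref{thm:primes} with $J=2\delta^{-2}$, $\varepsilon=\delta$ and $X=q^{\delta^2/C}$.
We take $n$ so large that
\begin{equation}\label{eq:Z}
Z:=q^{(\delta^{-2}+2)/n}\quad\text{satisfies}\quad Z^{10J}\le X.
\end{equation}
Choose $\delta=\delta(n)\to0$ slowly enough that this holds for all large $n$.
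We define $\mathcal{Q}_n$ as the set of primes $q$ for which $X$ is regular; for the remaining small $n$ the choice is immaterial.
Section \ref{sect:aside} shows that $\mathcal{Q}_n$ is infinite.
From now on $q\in\mathcal{Q}_n$.

Fix a smooth probability density $\phi$ with compact support in $(1,2)$, and define $b$ by
\[ b(\delta^2u)=u\sum_{j\ge1}\frac{\phi^{*j}(u)}j. \]
The Laplace transform of the right side is $-\widehat\phi{\,}'/(1-\widehat\phi)$.
In some half-plane $\Re s\ge-c$ its only pole is at $0$, with residue $1$.
So $b$ is smooth, vanishes for $u\le\delta^2$, and satisfies $b(u)=1+O(e^{-cu/\delta^2})$.
The reason for this choice is that, with $\exp_*$ the convolution exponential,
\begin{equation}\label{eq:short}
\exp_*\Bigl(-b(u)\frac{du}u\Bigr)\quad\text{is supported in }[0,2\delta^2].
\end{equation}
Indeed, it is the unit mass at $0$ minus a dilate of $\phi$.
For a fixed $h\ge2$, put
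\[ Y=[\exp S(-(1-b)e_h)]_\delta,\qquad E=[\exp S(-b\kappa e_h)]_{1/\delta},\qquad M=YE. \]
The polynomial $M$ is our substitute for $1/L(h)$.

\subsection{The Kuznetsov formula}
Call $D=D_0D_1E^l$ \textit{admissible} if $0\le l\le1/(100\delta)$, the polynomial $D_1$ has length at most $q^{1/25}$ and coefficients $\ll q^{O(1)}$, and
\[ D_0=\int_{\Re s_i=1}\Psi(s)\prod_{i=1}^rL(\LL s_i)\,ds,\qquad0\le r\le1/\delta. \]
Here $\Psi$ must be holomorphic for $\Re s_i>\frac14$ and vanish whenever two variables coincide.
It must satisfy
\begin{equation}\label{eq:Psi}
\Psi(s)\ll_Aq^{O(1)+0.65\sum\Re s_i}(1+|s|)^{-A}
\end{equation}
locally uniformly in $\Re s$.
Finally, $\int\Psi(s)\prod m_i^{-s_i}ds$ must vanish if some $m_i>q^{2/3}$.
Then $D$ has length at most $q^{\delta^{-2}}$, and restoring the Euler factor at $q$ does not change $D_0$.

Write $L(s,\pi_\infty)=\prod\Gamma_\R(s+\mu_i)$, and let $\varepsilon_\pi$ be the root number.
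Put $\eta_n=1/(n^2+1)$, so that $|\Re\mu_i|\le\frac12-\eta_n$.
A \textit{multiplier} is a symmetric holomorphic function of polynomial growth on the tube $|\Re\mu_i|<\frac12-\frac12\eta_n$, $\sum\mu_i=0$.
As $\overline\mu$ is a permutation of $-\mu$, the complex conjugate of a multiplier agrees on our family with a multiplier.

\begin{thm}\label{thm:Kuz}
There are $c=c(n)>0$ and a probability measure $\mathfrak m$ on $\Re\mu=0$, independent of $q$ and with finite moments, such that
\begin{align*}
\E\bigl[H(\mu)\,\varepsilon_\pi^j\,D(\pi)\overline{D'(\pi)}\bigr]&=\one_{j=0}\,\langle D,D'\rangle_n\int H\,d\mathfrak m\\
&\qquad+O\bigl(q^{-c}(1+\|D\|)(1+\|D'\|)\bigr)
\end{align*}
for admissible $D,D'$, integers $|j|\le1/\delta$, and multipliers with $|H(\mu)|\le(1+|\mu|)^{O(1)}$.
The norms are those of the Gaussian model.
\end{thm}

The proof has three steps.
\begin{enumerate}
\item\label{step1} The function $\theta_{D_0}$ is negligible where $\lambda_1\le q^{-0.66}$. A sublattice of index $m$ in $\Omega$ contains $m\Omega$, so it follows that $\theta_{D_0D_1}$ is negligible where $\lambda_1\le q^{-0.7}$.
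\item\label{step2} The function $\theta_D$ is negligible where $\lambda_1\le q^{-0.8}$.
\item\label{step3} The off-diagonal terms are supported where $\lambda_1\ll q^{-0.9}$.
\end{enumerate}

\subsection{The product of $L$-functions}
We prove step \ref{step1} by writing $\theta_{D_0}$ as a Rankin--Selberg period against an incomplete Eisenstein series on $GL_r$.
Fix $g$ in the support of $\theta_{D_0}$ with $\lambda_1\le q^{-0.66}$, and put
\[ \varphi(x)=\sum_{\gamma\in P(\Q)}f(x^{-1}\gamma g),\qquad\text{so that}\qquad\theta_{D_0}(g)=\bigl(\RR(T_{D_0})W_\varphi\bigr)(1). \]
The function $\varphi$ is left $P(\Q)$-invariant and cuspidal along $P$.
Its derivatives are $\ll q^{O(1)}$, and on its support $\lambda_1(\Omega_x)\ll q^{-0.66}$ and $|\det x|\asymp|\det g|$.

Embed $GL_i$ in the upper left corner, and let $B_i$ be its lower triangular subgroup, with left Haar measure.
Put $\chi_s(y)=\chi_0(y)\prod|y_{ii}|^{s_i}$ on $B_r$.
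We can choose $\chi_0$, a fixed product of real powers of the $|y_{ii}|$, so that for $p\ne3$ and every unramified Whittaker function $W$,
\begin{equation}\label{eq:unram}
\int_{B_r(\Q_p)}W(y)\chi_s(y)\,dy=\frac{\bigl(\prod_iL_p(\frac12+s_i)\,W\bigr)(1)}{\prod_{i<j}\zeta_p(1+s_j-s_i)}.
\end{equation}
Here each Euler factor acts as a power series of Hecke operators.
Indeed, by the Iwasawa decomposition the left side is the integral of $W$ over $GL_r(\Q_p)$ against a spherical section.
The Casselman--Shalika formula \cite{CS} evaluates the integral over the upper unipotent group, and gives the denominator.
What remains is the unramified Rankin--Selberg integral \cite{Co}.
This proves \eqref{eq:unram} for eigenfunctions $W$, and it follows for all $W$ by the linear independence of Schur polynomials.

Let $\Sigma=\{3,\infty\}$.
For $0\le i\le r$, let $I_i(s,\varphi)$ be the integral of $W_\varphi\chi_s$ over $B_i(\Q_\Sigma)\times B_r(\A^\Sigma)$.
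Whittaker functions decay rapidly when a simple root is large.
So these integrals converge absolutely on a fixed contour on which $\Re s_1$ and all $\Re(s_{i+1}-s_i)$ are large.
There they are $\ll\|\varphi\|_{O(1)}$, where $\|\varphi\|_A$ is the supremum of the derivatives of order at most $A$.
By \eqref{eq:unram},
\begin{equation}\label{eq:I0}
\theta_{D_0}(g)=\int\Psi^*(s)I_0(s,\varphi)\,ds,\qquad\Psi^*(s)=\Psi(s)\prod_{i<j}\zeta^{\Sigma}(1+s_j-s_i).
\end{equation}
The zeros of $\Psi$ cancel the poles of the zeta functions, so $\Psi^*$ is holomorphic and satisfies \eqref{eq:Psi}.

Next we replace $I_0$ by $I_r$.
For $x\in\Q_\Sigma^i$, let $n_i(x)$ be the unipotent matrix with $x$ above the diagonal in column $i+1$.
If $y\in GL_i$ has last row $y_i$, then $W(yn_i(x))=\psi(y_i\cdot x)W(y)$.
Let $\varpi_i$ be the measure $\overline{\psi(x_i)}\,\omega(x/t_i)\,dx$ on these matrices, where $\omega$ is a test function equal to $1$ near $0$ and $t_i\in\Q_\Sigma^\times$.
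Then $\RR(\varpi_i)$ multiplies $W(y)$ by an approximate identity in $y_i$, centered at $(0,\dots,0,1)$.
At $\infty$ this is a Schwartz function of width $|t_i|_\infty^{-1}$ whose higher moments vanish.

Write $y\in B_i$ as an element of $B_{i-1}$ times a matrix which differs from the identity only in its last row.
Take $|t_i|_3$ large in terms of the level.
With suitably normalized measures, Taylor's formula gives
\[ I_i(s,\RR(\varpi_i)\varphi_1)=I_{i-1}(s,\varphi_1)+O_A\bigl(|t_i|_\infty^{-A}(1+|s|)^A\|\varphi_1\|_{A+O(1)}\bigr). \]
We apply this to $\varphi_1=\RR(\varpi_{i-1})\cdots\RR(\varpi_1)\varphi$ with $|t_i|_\infty=q^{\epsilon_i}$, where $\epsilon_r$ and the ratios $\epsilon_{i-1}/\epsilon_i$ are small constants.
With negligible error, $I_0(s,\varphi)$ in \eqref{eq:I0} becomes $I_r(s,\varphi')$, where $\varphi'=\RR(\varpi_r)\cdots\RR(\varpi_1)\varphi$.
On the support of $\varphi'$ we still have $\lambda_1\ll q^{-0.655}$.

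Put $F(y)=\int\Psi^*(s)\chi_s(y)\,ds$, and let $U_1$ be the radical of the standard parabolic of type $(r+1,1,\dots,1)$.
The Fourier expansion of $\varphi'$ \cite{Co} gives
\[ \int_{U_1(\Q)\backslash U_1(\A)}\varphi'(uy)\overline{\psi(u)}\,du=\sum_{\gamma\in(U\cap GL_r)(\Q)\backslash GL_r(\Q)}W_{\varphi'}(\gamma y). \]
Integrate against $F$ over $B_r(\Q)\backslash B_r(\A)$.
Only the open Bruhat cell survives, because every other Weyl element sends some negative root to a simple root.
Thus $\theta_{D_0}(g)$ differs negligibly from
\begin{equation}\label{eq:period}
\int_{B_r(\Q)\backslash B_r(\A)}F(y)\int_{U_1(\Q)\backslash U_1(\A)}\varphi'(uy)\overline{\psi(u)}\,du\,dy.
\end{equation}

The matrix $uy$ preserves a complete rational flag, so $\lambda_1(\Omega_{uy})\ge\min(1,t)$, where $t=\min_i|y_{ii}|$.
Hence $t\ll q^{-0.655}$ on the support of the integrand.
The other $|y_{ii}|$ are $\ll t^{-r}$, as the determinant is bounded.
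In the integral for $F$, move the variable belonging to $t$ to real part $A$, and the others to real part $1$.
This gives $F(y)\ll_A(q/t)^{O(1)}(q^{0.65}t)^A$, so \eqref{eq:period} is negligible.

\subsection{The long factor}
We turn to step \ref{step2}.
Put $F_0=\theta_{D_0D_1}$, $T=T_{E^l}$ and $F=F_0*T=\theta_D$.
All derivatives of $F_0$ and $F$ are $\ll q^{O(1)}$.
Fix $g$ in the support of $F$ with $\lambda_1\le q^{-0.8}$.
Then $\Omega=\Omega_g$ satisfies \eqref{eq:support} with $B=\delta^{-2}$.

\subsubsection{The two gaps}
We have $\lambda_1^*\ll q^{B/n}$ and $\lambda_n^*\gg q^{0.8}$.
So there is $i<n$ with
\[ \lambda_i^*\le Z,\qquad\lambda_{i+1}^*\ge q^{1/n^2}\lambda_i^*. \]
Let $\VV'$ be the common kernel of the first $i$ minimal vectors of $\Omega^*$.
It is spanned by the first $n-i$ minimal vectors of $\Omega$, since their pairings with the former are integers of size $O(q^{-1/n^2})$.

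Suppose that $v\in\VV'$.
Then the radical $1+\Hom(\Q^n/\VV',\VV')$ lies in $P$.
On its real points, $u\mapsto F(ug)$ has mean zero, and is periodic under the homomorphisms which map $\Omega$ into $3\Omega$.
These periods contain a spanning set of operator norm $O(q^{-1/n^2})$, so $F(g)$ is negligible by $(*)$.
We may therefore assume that there is $\alpha\in\Omega^*$ with $|\alpha|\le Z$ and $\alpha(v)\ne0$.
Put $c=3|\alpha(v)|\ll Z$.

Next, there is $j\le J$ with
\[ \lambda_j\le q^{-0.79},\qquad\lambda_{j+1}\ge Z^2\lambda_j. \]
Otherwise \eqref{eq:Z} would give $\lambda_J\le q^{-0.79}$, contrary to \eqref{eq:support}.
Let $\VV$ be the span of the first $j$ minimal vectors.
Since $|\alpha|\lambda_j<1$, the form $\alpha$ vanishes on $\VV$, and so $v\notin\VV$.
After changing $g$ by an element of $P(\Q)$, we may assume that $\VV$ is spanned by the first $j$ basis vectors.

The stabilizer of $\VV$ has Levi subgroup $GL_j\times GL_{n-j}$, with $GL_j\subset P$, and radical $U'=1+\Hom(\Q^n/\VV,\VV)$.
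Put $U'_v=U'\cap P$.
The annihilator of $\VV$ is spanned by forms $\alpha'\in\Omega^*$ of length $O(1/\lambda_{j+1})$.
The annihilator of $\VV+\Q v$ is spanned by the forms $\alpha(v)\alpha'-\alpha'(v)\alpha$.
So the periods of $u\mapsto F(ug)$ in $U'_v(\R)$ contain a spanning set of norm $O(Z\lambda_j/\lambda_{j+1})=O(1/Z)$.
By $(*)$, this function on $U'(\R)$ differs negligibly from its mean along $U'_v(\R)$.

\subsubsection{The constant term}
For a left $P(\Q)$-invariant function $F_1$ with $vx$ bounded on its support, define
\[ \CC F_1(x)=\int_{U'_v(\Q)\backslash U'(\A)}F_1(ux)\,du. \]
This is left invariant under $U'(\A)$ and $GL_j(\Q)$, and $\CC$ commutes with right convolution.
To recover $F(g)$ from it we localize the vector $vx$.
Put
\[ \omega(x)=\omega_0\bigl(Z^2(vx_\infty-vg_\infty)\bigr)\prod_{p\mid c}\one\bigl(vx_p\in vg_p+c\Z_p^n\bigr). \]
Here $\omega_0$ is a radial test function whose restriction to a $j$-dimensional subspace has integral $1$ and vanishing moments of orders $1,\dots,A$.

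For $y\in\VV\otimes\A$, let $u(y)\in U'(\A)$ be the map $x\mapsto x+\alpha(x)y/\alpha(v)$.
Every element of $U'(\A)$ is uniquely $u_0u(y)$ with $u_0\in U'_v(\A)$, and it sends $v$ to $v+y$.
In $\CC(\omega F)(g)$, the finite part $y_f$ is confined to the closure of $c(\Omega\cap\VV)$, by the definition of $\omega$ and by \eqref{eq:support}.
For such $y_f$ we have $g_f^{-1}u(y_f)g_f\in K(3)$, which fixes $F$.
The integral over $u_0$ is the mean considered above.
Finally, $u(y_\infty)-1$ has norm $O(1/Z)$ on the support of $\omega$, and we expand in $y_\infty$ by Taylor's formula.
The result is
\begin{equation}\label{eq:recover}
\CC(\omega F)(g)=\frac{(cZ^2)^{-j}}{\operatorname{covol}(\Omega\cap\VV)}\Bigl(F(g)+O_A\bigl(q^{O(1)}Z^{-A}\bigr)\Bigr).
\end{equation}
So it suffices to show that $\CC(\omega F)(g)$ is negligible.

The operator $T$ involves only primes $p>X>c$, so it commutes with multiplication by $\omega$.
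Hence
\[ \CC(\omega F)=F_2*T,\qquad F_2=\CC(\omega F_0). \]
The function $F_2$ is right $K(c)$-invariant.
By \eqref{eq:support}, the integral defining it is over a set of volume $\ll q^{O(1)}$.
So its derivatives of order $i$ are $\ll_iq^{O(1)}Z^{2i}$.
Left translation by $U'(\A)$ does not change the lattice $\Omega_x\cap\VV$.
By step \ref{step1} and Minkowski's theorem,
\begin{equation}\label{eq:F2}
F_2(x)\text{ is negligible if }\operatorname{covol}(\Omega_x\cap\VV)\le q^{-0.75j}.
\end{equation}

\subsubsection{The action on $GL(j)$}
On left $U'(\A)$-invariant functions, $T$ acts through its Satake image in the Hecke algebra of $GL_j\times GL_{n-j}$.
This image is obtained by substituting $m^{s'}\tau'(m)+m^{s''}\tau''(m)$ for $\tau(m)$, with fixed real $s',s''$.
Let $E_m$ be the part of $\exp S(-b\kappa e_h)$ of degree $m$, for any integer $m\ge1$.
The substitution turns this exponential into a product of two exponentials.
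So the image of $E$ is a combination, of total mass $q^{O(1)}$, of translations on $GL_{n-j}$ times operators
\begin{equation}\label{eq:Eop}
\sum_mF_3(\log m)E_m
\end{equation}
on $GL_j$.
Here $F_3$ is supported in $[-1,\LL/\delta]$, and all its derivatives are $\ll q^{O(1)}$.
Split $F_3$ smoothly into a \textit{short} part, supported below $4j\delta^2\LL$, and a \textit{long} part, supported above $3j\delta^2\LL$.

Consider first the terms in which all $l$ factors are short.
They involve values of $F_2$ at points where the covolume of $\Omega\cap\VV$ has grown by a factor at most $e^{4jl\delta^2\LL}\le q^{0.01j}$.
This covolume was $\ll q^{-0.79j}$, so these terms are negligible by \eqref{eq:F2}.

In each other term we apply a long factor last.
Using the Iwasawa decomposition of $g$, we are left with the following claim.
\textit{Let $\varphi$ be a function on $GL_j(\Q)\backslash GL_j(\A)/K(c)$ whose derivatives of order $i$ are $\ll_iq^{O(1)}Z^{2i}$.
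Then a long operator \eqref{eq:Eop} makes $\varphi$ negligible at every point whose successive minima lie between $q^{-O(1)}$ and $q^{O(1)}$.}

After a smooth cutoff in the determinant, we may assume that the same bounds hold in $L^2$.
We decompose $\varphi$ spectrally.
Applying high powers of the generators of the center of the enveloping algebra, we see that the part with infinitesimal character larger than $Z^3$ is negligible.
By Langlands and M\oe glin--Waldspurger \cite{MW}, every representation in the remaining part has the Satake parameters of a sum of at most $j$ twists $\sigma_i\otimes|\det|^{s_i}$.
Here $\sigma_i$ is cuspidal with central character trivial on $\R_{>0}$, and $\Re s_i\ll1$, $s_i\ll Z^3$.
Each $\sigma_i$ has a $K(c)$-fixed vector, so its conductor divides $c^j$ \cite{MY}.
Its analytic conductor is thus $O(Z^{4J})$, and $\sigma_i\in\TT$ by \eqref{eq:Z}.

After passing to contragredients, the eigenvalue of \eqref{eq:Eop} is the integral of $F_3$ against
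\[ \exp_*\Bigl(-\sum_i\sum_mb(u(m))\frac{\kappa(m)\tau_{\sigma_i}(m)\Lambda(m)}{m^{1/2+h/\LL+s_i}\log m}\,\boldsymbol\delta_{\log m}\Bigr), \]
where $\boldsymbol\delta_t$ is the unit mass at $t$.
Only the first $\delta^{-3}$ convolution powers meet the support of $F_3$.
We apply \eqref{eq:PNT} to one variable at a time.
With negligible error, this removes the $\sigma_i\ne\one$, and replaces the sum over $m$ for each $\sigma_i=\one$ by the measure $b(t/\LL)e^{(1/2-h/\LL-s_i)t}\,dt/t$.
By \eqref{eq:short}, the convolution exponential is now supported in $[0,2j\delta^2\LL]$, where $F_3$ vanishes.
So the eigenvalue is negligible.

The image of $\varphi$ is therefore negligible in $L^2$, and the same argument applies to its derivatives.
Sobolev's inequality at the given point loses only $q^{O(1)}$.
This proves the claim, and with it step \ref{step2}.

\subsection{The off-diagonal terms}
We now prove step \ref{step3} and Theorem \ref{thm:Kuz}.
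By conjugation we may assume $j\le0$.
We insert $\overline H\varepsilon_\pi^{|j|}$ in \eqref{eq:Parseval} by applying operators to $\Theta_{D'}$.

Write the multiplier as $(n-\sum\mu_i^2)^{A_0}H_0(\mu)$, where $A_0$ is so large that $H_0$ decays like a high power of $|\mu|$.
The first factor is the eigenvalue of a differential operator.
The Euclidean Fourier transform of $H_0$ decays exponentially, at the rate given by the tube.
We cut it off smoothly at a small multiple of $\log q$.
This changes $H$ by $O(q^{-c}(1+|\mu|)^{2A_0})$ on $|\Re\mu_i|\le\frac12-\eta_n$.
By the spherical Paley--Wiener theorem \cite{He}, the modified $H_0$ is the eigenvalue of convolution by a bounded function, supported on matrices of determinant $\pm1$ and norm at most $q^{1/20}$.
It suffices to prove the theorem for modified multipliers and for polynomials $H$, with negligible error.
The difference is then handled by Cauchy--Schwarz and the polynomial case.

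The root number is $\chi(q)$ times a function of the central character of $\pi$.
Indeed, the central character determines both $\pi_3$ and the Gauss sum of $\chi$.
Such a function is the eigenvalue of a combination of central translations by $\widehat\Z^\times$, and these do not change $\Omega_g$.
Let $K_1\subset GL_n(\Z_q)$ be the stabilizer of $v$ modulo $q$.
By the formula for the Whittaker function of a newvector \cite{Mi}, the double coset $K_1\operatorname{diag}(q,\dots,q,1)K_1$ acts on the newvector by $q^{(n-1)/2}$ times the product of the unramified parameters.
This product has modulus $1$.
Taking the adjoint and multiplying by the scalar $q$, we find that $K_1\operatorname{diag}(1,\dots,1,q)K_1$ acts by $q^{(n-1)/2}\chi(q)$.

Let $\Theta'$ be the result of applying these operators and $\RR(z)$ to $\Theta_{D'}$.
Comparing determinants, only $Z^{-2}\le z\le Z^2$ contributes to \eqref{eq:Parseval}.
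Unfolding gives
\[ \langle\Theta_D,\Theta'\rangle=\int_{P(\Q)\backslash GL_n(\A)}\omega_q(g)\theta_D(g)\overline{\Theta'(g)}\,dg. \]
The support of $\theta_D$ has volume $\ll q^{O(1)}$, and $\Theta'\ll q^{O(1)}$ on it.
By step \ref{step2}, we may discard or restore the region $\lambda_1\le q^{-0.8}$ at will.

Suppose that $j=0$.
The terms of $\Theta'(g)$ are indexed by vectors $v'=v\gamma\in\Omega_g$ with $|v'|\le q^{1/10}$ and $v'g_q\equiv v\pmod q$.
If $\omega_q(g)\ne0$, then $(v-v')/q\in\Omega_g$.
So either $v'=v$ or $\lambda_1\ll q^{-0.9}$, and only the term $v'=v$ remains.
In this term, $\omega_q^2$ averages to $1$ over $GL_n(\Z_q)$.
We are left with an inner product of two mirabolic series, and hence of two Whittaker functions.
After integration over $z$, it is a fixed positive constant times $\langle D,D'\rangle_n\int H\,d\mathfrak m$.
Here $\mathfrak m$ is the normalized spectral measure of the smooth spherical vector defined by $f_\infty$ in $L^2(\R_{>0}U(\R)\backslash GL_n(\R),\overline\psi)$.
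This representation is tempered, since it is induced from an amenable group.
The case $D=D'=H=1$ identifies the constant with $\sum w_\pi$, up to a negligible error.

Suppose that $j<0$.
If $v'g_q\equiv v\pmod q$ and $y\in K_1\operatorname{diag}(1,\dots,1,q)K_1$, then $v'g_qy\equiv0\pmod q$.
So $v'/q\in\Omega_{gy}$, and further integral matrices only enlarge the lattice.
Hence $\Theta'$ is supported where $\lambda_1\ll q^{-0.9}$, and the whole integral is negligible.
This completes the proof of Theorem \ref{thm:Kuz}.

\section{The moments}\label{sect:moments}

\subsection{The integer moments}
Put
\[ \gamma_\mu(s)=e^{s^2}\prod_i\frac{\Gamma_\R(\frac12+s+\mu_i)}{\Gamma_\R(\frac12+\mu_i)},\qquad\Xi(a)=e^{a/2}\gamma_\mu\Bigl(\frac a\LL\Bigr)L\Bigl(\frac12+\frac a\LL,\pi\Bigr). \]
Then $\Xi$ is entire, $\Xi(0)=L(\frac12,\pi)$, and
\[ \Xi(a)=\varepsilon'\,\overline{\Xi(-\overline a)},\qquad\varepsilon'=\varepsilon_\pi\prod_i\frac{\Gamma_\R(\frac12-\mu_i)}{\Gamma_\R(\frac12+\mu_i)}. \]
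Let $\mathcal G$ be the Laplace transform of a smooth probability density supported in $[-\frac1{10},\frac1{10}]$, and let $\Delta(x)=\prod_{i<j}(x_i-x_j)$.
A \textit{twist} is a sum of boundedly many admissible polynomials $D_1E^l$, each with Gaussian $L^4$-norm $\ll\LL^{O(1)}$.

\begin{lem}\label{lem:moments}
Let $T,T'$ be twists, let $r=r_1+r_2\le1/\delta$, and let $|a_1|,\dots,|a_r|\le R$. Then
\begin{align*}
&\Delta(a)\,\E\Bigl[T\overline{T'}\prod_{i\le r_1}\Xi(a_i)\prod_{i>r_1}\overline{\Xi(-\overline{a_i})}\Bigr]\\
&\quad=(-1)^{r_2}\sum_{|I|=r_1}\int\Bigl\langle T\prod_{i\in I}L(x_i),\,T'\prod_{i\notin I}L(-\overline{x_i})\Bigr\rangle_n\\
&\qquad\qquad\times\Gamma_I(x)\Delta(x)\prod_{i\le r}\frac{e^{\pm x_i/2}\mathcal G(x_i-a_i)}{x_i-a_i}\frac{dx_i}{2\pi i}+O(q^{-c}).
\end{align*}
Here $\Re x_i=\pm(R+1)$, with the sign $+$ exactly for $i\in I$.
The function $\Gamma_I$ is $O_n(1)$, and tends to $1$ locally uniformly as $q\to\infty$.
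\end{lem}
\begin{proof}
As in \cite{CIS}, we put a polynomial inside the approximate functional equation.
Cauchy's theorem gives
\[ \Delta(a)\prod_i\Xi(a_i)=\sum_{I\subset\{1,\dots,r\}}(-1)^{r-|I|}\int\Delta(x)\prod_i\frac{\Xi(x_i)\mathcal G(x_i-a_i)}{x_i-a_i}\frac{dx_i}{2\pi i}. \]
Multiply by $\varepsilon'^{-r_2}$, and apply the functional equation for $i\notin I$.
The term $I$ then carries the factor $\varepsilon'^{\,r_1-|I|}$.

By Stirling's formula, $\gamma_\mu(s)=\int k_\mu(y)e^{sy}dy$, where $k_\mu(y)$ is a multiplier with
\[ k_\mu(y)\ll_A(1+|\mu|)^{O_A(1)}\min(e^{\eta_ny/4},e^{-Ay}). \]
Move the contours into the region of absolute convergence, and insert this formula in each variable.
The ranges $y_i>\LL/20$ are negligible.
Write $\Delta(x)$ as the product of the Vandermonde polynomials of $I$ and of its complement, times a sum of monomials.
For fixed $y$, the integral over $x$ becomes a finite sum of products $D_0(\pi)\overline{D_0'(\pi)}$.
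Both factors are of the admissible form, since $\frac12+\frac1{10}+\frac1{20}=0.65$.
Also $D_0T$ and $D_0'T'$ have Gaussian norm $\ll\LL^{O(1)}$, as one sees on the original contours.

Theorem \ref{thm:Kuz} removes the terms with $|I|\ne r_1$ and evaluates the others.
Restoring the integrals over $y$ gives the lemma, with
\[ \Gamma_I(x)=\int\prod_{i\in I}\gamma_\mu(x_i/\LL)\prod_{i\notin I}\gamma_{-\mu}(-x_i/\LL)\,d\mathfrak m(\mu).\qedhere \]
\end{proof}

\subsection{The unitary group}\label{sect:unitary}
The same formula holds for $A\in\mathcal{U}_N$, with the following dictionary.
Replace $\LL$ by $N$, and put
\[ S(c)=-\sum_{j\ge1}c(j/N)\frac{\operatorname{tr}A^j}j,\qquad\langle c,c'\rangle=\sum_{j\ge1}\frac{c(j/N)\overline{c'(j/N)}}j. \]
Then $L(a)=\det(1-e^{-a/N}A)$.
Take $\Xi(a)=e^{a/2}L(a)$, $\varepsilon'=\det(-A)$, $Y=1$ and $E=M=1/L(h)$.
The factors $D_1$ are symmetric polynomials of degree at most $N/25$ in the eigenvalues.
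In the Gaussian model, the $\operatorname{tr}A^j/\sqrt j$ are independent standard Gaussians.

Run the proof of Lemma \ref{lem:moments} with $\Delta_N(x)=\Delta(N(1-e^{-x_1/N}),\dots,N(1-e^{-x_r/N}))$ in place of $\Delta(x)$.
As in Bump and Gamburd \cite{BG}, we use the dual Cauchy identity
\[ \Delta(t)\prod_{i\le r}\det(1-t_iA)=\sum_\lambda(-1)^{|\lambda|}s_\lambda(A)\det\bigl(t_i^{\lambda'_j+r-j}\bigr). \]
It shows that $D_0$ and $D'_0$ involve only partitions with at most $0.6N+O(r)$ rows.
Multiplication by $D_1$ adds at most $N/25$ rows, and each factor $M$ adds at most one.
So all the partitions have fewer than $N$ rows.
Their Haar inner products are the Gaussian ones, and vanish if a nonzero power of $\det A$ is inserted.
Hence Lemma \ref{lem:moments} holds exactly, with $\Delta_N$, the Gaussian inner product, and $\Gamma_I=1$.
Note that $\Delta_N\to\Delta$, with polynomial bounds on the contours.

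From here on we treat both cases together.
We write $o(1)$ for a quantity whose $\limsup$ as $q\to\infty$ in $\mathcal{Q}_n$ tends to $0$ as $n\to\infty$, or which tends to $0$ as $N\to\infty$.
The parameters $k,h,r,R$ are fixed in this limit.
Implied constants are independent of $n$ and $h$, once $q$ or $N$ is large enough.

\subsection{The limit law}
Put
\[ V=[L(h)^k]_{1/100},\qquad\NN=\|L(h)^k\|^2=\exp(k^2\|e_h\|^2). \]
Then
\begin{equation}\label{eq:norm}
\NN\sim\Bigl(\frac23\cdot\frac{\log q}{2h}\Bigr)^{k^2},\qquad\text{respectively}\qquad\NN\sim\Bigl(\frac N{2h}\Bigr)^{k^2}.
\end{equation}
Let $\|\cdot\|_{*,p}$ be the $L^p$-norm for the Gaussian measure multiplied by $|L(h)|^{2k}/\NN$.
Under this probability measure, $S(c)$ is a complex Gaussian with mean $k\langle c,e_h\rangle$ and variance $\|c\|^2$.
The weights defining $\langle c,c'\rangle$ give mass $O(1)$ to each dyadic interval in $u$.
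It follows that
\begin{equation}\label{eq:ratio}
\|(L(x)/L(h))^\alpha\|_{*,p}\ll(h|x|)^{O(1)}\qquad(\Re x\ge1)
\end{equation}
for fixed $\alpha$ and $p$.
Moving the contour in \eqref{eq:trunc} to $\Re z=-h/200$, we deduce that
\begin{equation}\label{eq:V}
\|VL(h)^{-k}-1\|_{*,p}\ll e^{-h/500}.
\end{equation}

We also have
\begin{equation}\label{eq:M}
\|ML(h)-1\|_{*,p}=o(1).
\end{equation}
Indeed, by \eqref{eq:trunc}, $ML(h)$ is the integral of $\exp S(c)$ against $\widetilde w(z)\widetilde w(z')\,dz\,dz'/(2\pi i)^2$, where
\[ c=e_h\cdot\bigl((1-b)(1-e_{z/\delta})+b(1-e_{\delta z'})-b(\kappa-1)e_{\delta z'}\bigr). \]
The first two terms contribute $O(\log(1+\delta|z|+\delta|z'|))$ to $\|c\|^2$ and to $\langle c,e_h\rangle$.
By \eqref{eq:close}, the third contributes $O(\delta^{1/2}\log(1/\delta))$.
The implied constant in \eqref{eq:close} is absolute, and $\delta\to0$ as $n\to\infty$.
So \eqref{eq:M} follows by dominated convergence.

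Write $\|\Xi\|=\max_{|a|\le R}|\Xi(a)|$.
In Lemma \ref{lem:moments} we may divide by $\Delta(a)$, by placing the $a_i$ on circles of distinct larger radii and using the maximum principle.
Cauchy--Schwarz, \eqref{eq:ratio} and subharmonicity then give, for every twist $T$ and integer $r\ge0$,
\begin{equation}\label{eq:UB}
\E\,\|\Xi\|^{2r}|T|^2\ll\NN h^{O(1)}\|TL(h)^{r-k}\|_{*,4}^2+q^{-c}.
\end{equation}
The last term is absent for $\mathcal{U}_N$.

\begin{lem}\label{lem:law}
For $\Phi$ as in Theorem \ref{thm:general}, there is a number $m_h(\Phi)$, the same in both cases, such that
\[ \NN^{-1}\,\E\,|V|^2\Phi(M\Xi)=m_h(\Phi)+o(1). \]
\end{lem}
\begin{proof}
We regard $M\Xi$ as a random entire function, as is done for characteristic polynomials in \cite{CNN}, and we weight its law by $|V|^2/\NN$.
Its mixed moments are given by Lemma \ref{lem:moments} with $T=VM^{r_1}$ and $T'=VM^{r_2}$.
In the inner product there, \eqref{eq:ratio}--\eqref{eq:M} allow us to replace $M$ by $1/L(h)$.
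Expand $V$ by \eqref{eq:trunc}.
We obtain integrals of $\NN^{-1}\langle\exp S(c),\exp S(c')\rangle_n$, where
\[ c=k\,e_{h+100z}+\sum_{i\in I}(e_{x_i}-e_h), \]
and $c'$ is of the same form.
These functions are bounded, and equal $k$ at $u=0$.
By \eqref{eq:exp}, \eqref{eq:rows} and Mertens' theorem, the normalized inner product is
\[ \exp\int_0^\infty\bigl(c(u)\overline{c'(u)}-k^2e^{-2hu}\bigr)\frac{du}u+o(1). \]
For $\mathcal{U}_N$ the same limit arises from Riemann sums.
The bound \eqref{eq:ratio} justifies passing to the limit under the integrals.
So all mixed moments converge, and their limits are the same in both cases.

For $|t|\le1$ and $0<\rho\le1$ we have
\[ |1-\rho t|^2=\rho|1-t|^2+(1-\rho)(1-\rho|t|^2)\ge\rho|1-t|^2. \]
Hence $|M\Xi(a)|\le e^{h/2}$ on $\mathcal{U}_N$ for $0\le a\le1$.
The limiting moments of the values at finitely many points of $[0,1]$ thus determine a unique, compactly supported measure.

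By \eqref{eq:UB} and Montel's theorem, the weighted laws of $M\Xi$ are tight on the space of entire functions.
An entire function is determined by its values at the rational points of $[0,1]$.
So the laws converge as $N\to\infty$.
They converge to the same limit along any sequence of pairs $(n,q)$ with $n\to\infty$ and $q\in\mathcal{Q}_n$ large enough in terms of $n$.
Finally, continuity at $0$ and homogeneity give $|\Phi(f)|\ll\|f\|^{2k}$.
So \eqref{eq:UB} with $r>k$ gives uniform integrability, and the lemma follows.
\end{proof}

\subsection{The real exponent}
It remains to remove the factor $|V|^2|M|^{2k}$, which should be close to $1$.

\begin{lem}\label{lem:remove}
There is $c'>0$ such that, for large $h$,
\[ \E\,\|\Xi\|^{2k}\,\bigl|1-|V|^2|M|^{2k}\bigr|\ll\NN\bigl(\exp(-c'h^{1/4})+o(1)\bigr). \]
\end{lem}
\begin{proof}
Call a quantity \textit{small} if it satisfies a bound of this form.
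We split the primes into blocks, following Harper \cite{Ha}, Radziwi\l\l\ and Soundararajan \cite{RS}, and Heap, Radziwi\l\l\ and Soundararajan \cite{HRS}.

Fix an integer $r\ge2k$.
Choose $0=u_0<u_1<\dots<u_I=h^{-1/2}$, with $u_1\asymp(\log\LL)^{-4}$ and $u_{i+1}=eu_i$ for $i\ge1$.
Let $S_i$ be the part of $S(e_h)$ with $u_{i-1}<u\le u_i$, and put
\[ K_i=\lceil u_i^{-1/2}\rceil,\qquad N_i(\alpha)=\sum_{j<5rK_i}\frac{(\alpha S_i)^j}{j!},\qquad Q_i=(S_i/K_i)^{K_i}. \]
Since $\sum K_iu_i\ll h^{-1/4}$, the products used below are short enough to be twists.
For $|\alpha|\le r$ we have the pointwise bounds
\begin{equation}\label{eq:pointwise}
|N_i(\alpha)e^{-\alpha S_i}-1|\le e^{4r|S_i|-5rK_i},\qquad|Q_i|\le e^{|S_i|-K_i}.
\end{equation}
In the weighted Gaussian model the $S_i$ are independent, with mean and variance $O(K_i^{1/2})$.
So both expressions in \eqref{eq:pointwise} have $\|\cdot\|_{*,p}$-norm $O(e^{-K_i/2})$, even after multiplication by $e^{r|S_i|}$.
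The same estimates without the weight give the $L^4$-bounds required of twists.

Call $\pi$, or $A$, \textit{bad} if $|S_i|>K_i$ for some $i$.
If $i$ is the first such index, apply $y^{2k}\le1+y^{2r}$ to $y=\|\Xi\|\,|\exp(-\sum_{j<i}S_j)|$.
Together with \eqref{eq:pointwise}, this gives
\[ \|\Xi\|^{2k}\ll\Bigl|Q_i\prod_{j<i}N_j(k)\Bigr|^2+\|\Xi\|^{2r}\Bigl|Q_i\prod_{j<i}N_j(k-r)\Bigr|^2. \]
The part of $S(e_h)$ with $u>u_i$ has mean and variance $O(\log K_i)$.
So by \eqref{eq:UB}, the right side has average $\ll\NN(hK_i)^{O(1)}e^{-K_i}+q^{-c}$.
Summing over $i$, we find that $\E\,\one_{\mathrm{bad}}\|\Xi\|^{2k}$ is small.

Now put
\[ V_0=\prod_iN_i(k),\qquad M_0=\prod_iN_i(-1),\qquad y=|M|\,\|\Xi\|,\qquad y_0=|M_0|\,\|\Xi\|. \]
The part of $S(e_h)$ with $u>u_I$ has mean and variance $O(e^{-\sqrt h})$.
Hence $V_0L(h)^{-k}-1$ and $M_0L(h)-1$ have $\|\cdot\|_{*,p}$-norm $O(\exp(-\frac12h^{1/4}))$.
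Apply \eqref{eq:UB} to the twists $V-V_0$, $V_0(M-M_0)$ and $V_0Q_i$, and use \eqref{eq:V} and \eqref{eq:M}.
This shows that
\[ \E|V-V_0|^2,\qquad\E|V_0|^2|y-y_0|^2,\qquad\E\,\one_{\mathrm{bad}}|V_0|^2 \]
are small.
In the same way,
\[ \E\,(|V|^2+|V_0|^2)(1+y+y_0)^{2r}\ll\NN h^{O(1)}. \]
We have $|y^{2k}-y_0^{2k}|\ll|y-y_0|^{\min(1,2k)}(1+y+y_0)^{2k}$.
H\"older's inequality therefore shows that
\[ \E\bigl||V|^2y^{2k}-|V_0|^2y_0^{2k}\bigr|\qquad\text{and}\qquad\E\,\one_{\mathrm{bad}}|V_0|^2y_0^{2k} \]
are small.
Outside the bad set, \eqref{eq:pointwise} gives $\|\Xi\|^{2k}=(1+O(e^{-K_I}))|V_0|^2y_0^{2k}$.
Combining these estimates proves the lemma.
\end{proof}

\subsection{Proof of Theorems \ref{thm:KS} and \ref{thm:general}}
Since $\Phi(M\Xi)=|M|^{2k}\Phi(\Xi)$, Lemmas \ref{lem:law} and \ref{lem:remove} and \eqref{eq:norm} show that both
\[ (\tfrac23\log q)^{-k^2}\,\E\,\Phi(\Xi)\qquad\text{and}\qquad N^{-k^2}\int_{\mathcal{U}_N}\Phi(\Xi)\,dA \]
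equal
\[ (2h)^{-k^2}m_h(\Phi)+O\bigl(\exp(-c'h^{1/4})\bigr)+o(1). \]
Neither of them depends on $h$.
Letting $h\to\infty$, we see that they converge to a common limit.
For $\Phi(f)=|f(0)|^{2k}$ this is Theorem \ref{thm:KS}.
The estimates are locally uniform in $k$, and the proof of Lemma \ref{lem:law} allows $k$ to vary along a convergent sequence, which gives the stated uniformity.

For Theorem \ref{thm:general}, apply the result to $f\mapsto\Phi(e^{-a/2}f)$.
It remains to remove the factor $\gamma_\mu(a/\LL)$, whose reciprocal grows at most polynomially in $\mu$.
We have $\E(1+|\mu|)^A\ll_{n,A}1$ by Theorem \ref{thm:Kuz}, and $\E\|\Xi\|^{2r}\ll\LL^{O(1)}$ by \eqref{eq:UB}.
So the $\pi$ with $|\mu|>e^{\sqrt\LL}$ contribute $o(1)$.
For the others, $\gamma_\mu(a/\LL)\to1$ uniformly.
By Montel's theorem, $\Phi$ is uniformly continuous on any set of functions bounded in $|a|\le R+1$.
Removing the factor therefore changes $\Phi$ by $o(1)\max_{|a|\le R+1}|\Xi(a)|^{2k}$.
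By the result just proved, the average of this is $o((\log q)^{k^2})$.
\qed

\section{Aside on the exceptional levels}\label{sect:aside}

We check that $\mathcal{Q}_n$ is infinite, by the argument of Landau and Page.
If all large $X$ are regular, there is nothing to prove.
Otherwise take an arbitrarily large irregular $X_1$, with exceptional zero $\beta_0+i\gamma_0\in\ZZ(\one)$.
Define $X_2>X_1$ by $(1-\beta_0)\log X_2=c_0$.
For $X_2\le X<X_2^2$ this zero still belongs to $\ZZ(\one)$.
By Lemma \ref{lem:unique} it is the only one with $\beta>1-2c_0/\log X$, and it is no longer exceptional.
So every such $X$ is regular.
Hence $\mathcal{Q}_n$ contains all primes in intervals $[q_0,q_0^2)$ with $q_0$ arbitrarily large.

By Lemma \ref{lem:unique} and complex conjugation, an exceptional zero in $\ZZ(\one)$ is a real zero of the standard $L$-function of a self-dual cusp form of rank at most $J$.
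That is, it is a Landau--Siegel zero.
If no such zeros exist, we may decrease $c_0$ so that every large $X$ is regular, and the theorems then hold as $q$ runs over all primes.
We do not know how to remove the restriction without this hypothesis.
Landau--Siegel zeros are known to distort the spacing of zeros in other settings \cite{CI}, and we would expect them to change the constant at non-integer $k$, but we have not proved this.

\end{document}
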